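\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}

\theoremstyle{definition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\tr}{{\rm tr}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Holomorphic convexity of Anosov loci]{Holomorphic convexity of spaces of complex Anosov representations}
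\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a hyperbolic group $\Gamma$ and a complex semisimple group $G$, we study the complex geometry of the locus of Anosov representations in the character variety. We prove that it is always a Kobayashi hyperbolic Stein space, that it is hyperconvex whenever $\Gamma$ is one-ended, and that the Borel Anosov locus is Kobayashi complete. This extends to arbitrary rank the theorems of Bers--Ehrenpreis and Krushkal on Teichm\"uller spaces. We also establish a Bers inequality for $\SL_n$-opers, and deduce that the higher rank Bers slices are bounded hyperconvex domains.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Anosov representations, introduced in \cite{Lab} and \cite{GW}, play in higher rank the role that convex cocompact Kleinian groups play in rank one. When the target group is complex, they form an open subset of an affine variety, and the prototype of such a set is the quasi-Fuchsian space. The first question of function theory about an open set is whether it is a domain of holomorphy. For the quasi-Fuchsian space the answer has been known since the 1960s, but the classical arguments use quasiconformal maps and univalent functions, and neither is available in higher rank. To the best of our knowledge, the question remained open there even for surface groups. We answer it for all hyperbolic groups and all complex semisimple groups.

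\subsection{The rank one picture}\label{rankone}
We begin by recalling the statements that we are going to extend.

\subsubsection{Teichm\"uller spaces}
Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$. Its quasi-Fuchsian space is a product of two Teichm\"uller spaces. Bers realized the Teichm\"uller space as a domain in the space of projective structures on $\Sigma$, now called the {\em Bers slice}. This domain is bounded, and the translation lengths of the corresponding Kleinian groups are at most twice the hyperbolic lengths on $\Sigma$, see \cite{Bers}. Bers and Ehrenpreis showed in \cite{BE} that it is a domain of holomorphy. By \cite{Roy}, its Kobayashi metric is the Teichm\"uller metric, and so is complete. Finally, answering a question of Gromov, Krushkal proved in \cite{Kru} that it is {\em hyperconvex}, i.e., it admits a bounded plurisubharmonic exhaustion. Another proof, through extremal lengths, is given in \cite{Miy}.

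\subsubsection{Schottky spaces}
Hyperconvexity is not a formal consequence of convex cocompactness. A Schottky group can degenerate holomorphically over a punctured disc, and this rules out a bounded exhaustion, see Remark~\ref{freerem}. Thus, a general statement must take the structure of the group into account.

\subsection{Complex Anosov representations}
In higher rank, much of the existing work concerns the geometric objects attached to a complex Anosov representation: the compact manifolds it uniformizes are studied in \cite{DS} and \cite{AMTW}, and its limit set, in the hyperconvex case, in \cite{FPV}. (Hyperconvexity of a representation is a transversality condition, unrelated to the property of complex spaces considered here.) Holomorphic families are studied in \cite{MB}, where the stability theory of \cite{Sul} and \cite{DD} is extended to higher rank, and the holonomy of opers is studied in \cite{San}.

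\subsection{Outline of the paper}
Fix a non-elementary hyperbolic group $\Gamma$. Most of the work is done for the locus $\CA_n$ of projective Anosov representations in the $\SL_n(\CC)$-character variety, and the general case is obtained by pulling back along a finite morphism.

\subsubsection{Two invariants}
In \S\ref{invsec} we introduce two invariants built from the eigenvalues. The {\em gap function} is the infimum over $\gamma\in\Gamma$ of the normalized gap between the two largest eigenvalues of $\gamma$. By a theorem of Kassel and Potrie \cite{KP}, it is positive precisely on $\CA_n$, and it controls the boundary of $\CA_n$ inside the character variety. The {\em residue function} of a loop of representations assigns to $\gamma$ the winding number of the ratio of its extreme eigenvalues. It controls the behavior of $\CA_n$ at infinity.

\subsubsection{Main results}
Theorem~\ref{steinthm} asserts that Anosov loci are Stein and Kobayashi hyperbolic. In addition, $\CA_n$ embeds in a polydisc, and polynomials in the traces and the inverses of the top eigenvalues are dense in $\CO(\CA_n)$. Theorem~\ref{hyperthm} asserts that for one-ended $\Gamma$ the Anosov loci are hyperconvex, and that holomorphic maps to them have no isolated singularities. Theorem~\ref{kobthm} gives the Kobayashi completeness in the Borel case.

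\subsubsection{The methods}
The proofs are short, and the one deep input on Anosov representations is the criterion of \cite{KP}. The normalized gaps are positive plurisuperharmonic functions, so the maximum principle bounds them from below on compact sets, uniformly in $\gamma$. Such a bound can be rewritten as a system of inequalities on holomorphic functions, and this gives the holomorphic convexity.

For the hyperconvexity we need global logarithms of the eigenvalue ratios, and the residue function is the obstruction to their existence. We show in Proposition~\ref{resprop} that a non-zero residue produces a proper non-empty open and closed subset of the Gromov boundary. Hence all residues vanish when $\Gamma$ is one-ended.

\subsubsection{Bers slices}
In \S\ref{opersec} we turn to $\SL_n$-opers on a fixed surface $\Sigma$. We prove that on the Anosov component of the Fuchsian oper, translation lengths are bounded by a multiple of the hyperbolic lengths on $\Sigma$, with a constant depending only on $n$. It follows that this component is a bounded hyperconvex domain, see Theorem~\ref{bersthm}. The estimates on univalent functions are replaced by Lemma~\ref{koebelem} on connected families of zero-free functions.

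\subsubsection{Comparisons}
The hypothesis of Proposition~\ref{gapprop} is a case of the proximal stability of \cite{MB}, and in rank one its conclusion follows from the $\lambda$-lemma, as in \cite{Sul}. Harnack's inequality is used in \S\ref{kobsec} in the way that is customary for multipliers of Kleinian groups, and the rescaling in Lemma~\ref{koebelem} follows Zalcman \cite{Zal}. For $n=2$, Theorem~\ref{bersthm} is the classical result recalled in \S\ref{rankone}, except that we do not obtain the classical constant.

\subsubsection{Open questions}
We do not know whether the Kobayashi metric is complete outside the Borel case, nor whether the higher Bers slices are contractible. Also, we do not prove the higher rank form of Sullivan's theorem that stability implies convex cocompactness: Proposition~\ref{gapprop} needs one Anosov point to start from.

\subsection{Notation and conventions}
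Throughout, $\Gamma$ is a non-elementary word hyperbolic group, $\partial\Gamma$ is its boundary, and $\Gamma_\infty$ is the set of elements of infinite order. Recall that $\Gamma$ is one-ended if and only if $\partial\Gamma$ is connected. We fix a word length $|\gamma|$ and set $|\gamma|_\infty=\lim_k|\gamma^k|/k$. For $\gamma\in\Gamma_\infty$ this number is positive, and $\gamma^+,\gamma^-\in\partial\Gamma$ denote the attracting and the repelling fixed points.

The eigenvalues $\lambda_i$ and the singular values $\sigma_i$ of an element of $\SL_n(\CC)$ are listed by decreasing absolute value. The element is {\em proximal} if $|\lambda_1|>|\lambda_2|$. Complex spaces are reduced, and psh stands for plurisubharmonic. A Stein space is {\em hyperconvex} if it carries a continuous psh function $\varphi<0$ such that $\{\varphi\le-\varepsilon\}$ is compact for all $\varepsilon>0$. The unit disc $\DD$ is given the metric $2|dz|/(1-|z|^2)$.

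\section{Eigenvalue invariants of Anosov representations}\label{invsec}

\subsection{Character varieties}\label{charsec}
For a connected complex semisimple group $G$, let $\CX(G)=\Hom(\Gamma,G)/\!\!/G$, and let $\pi\colon\Hom(\Gamma,G)\to\CX(G)$ be the projection. It is a quotient map for the classical topologies by \cite{Nee}. Its fibers are connected, because the closures of all orbits in a fiber contain the same closed orbit. If $\tau\colon G\to\SL_n(\CC)$ is an algebraic homomorphism with finite kernel, then the induced morphism $\tau_*$ from $\CX(G)$ to $\CX_n:=\CX(\SL_n(\CC))$ is finite. For a closed embedding this is Vinberg's theorem \cite{Vin}, and for an isogeny it is clear.

By \cite{Pro}, there is a finite set $S\subset\Gamma$ such that the trace functions $\tr_\gamma$, $\gamma\in S$, give a closed embedding $\CX_n\hookrightarrow\CC^S$. We fix such an $S$ with $S_\infty:=S\cap\Gamma_\infty$ non-empty, and set $\|\chi\|=\max_{\gamma\in S}|\tr_\gamma(\chi)|$. The characteristic polynomial of $\rho(\gamma)$ depends only on $\pi(\rho)$, and its coefficients are regular functions on $\CX_n$. We denote its roots by $\lambda_i(\gamma)$. Since $|\lambda_n|\le1$, we have
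\begin{equation}\label{traceeq}
\|\chi\|\le n\max_{\gamma\in S_\infty}\left|\frac{\lambda_1(\gamma)}{\lambda_n(\gamma)}\right|(\chi).
\end{equation}

\subsection{Anosov loci}

\subsubsection{The definition}
Let $\theta$ be a set of simple roots of $G$, and let $\kappa$ be the Cartan projection. We always assume that $\theta$ contains a root of each simple factor of $G$. A representation $\rho$ is {\em $\theta$-Anosov} if there are $c,C>0$ such that $\alpha(\kappa(\rho(\gamma)))\ge c|\gamma|-C$ for all $\alpha\in\theta$ and $\gamma\in\Gamma$. This is equivalent to the original definition by \cite{KLP} and \cite{BPS}. If $\theta$ consists of all simple roots, $\rho$ is called {\em Borel Anosov}. If $G=\SL_n(\CC)$ and the condition is imposed only on $\log(\sigma_1/\sigma_2)$, it is called {\em projective Anosov}. The sets of characters of $\theta$-Anosov and of projective Anosov representations are denoted by $\CA_\theta(G)\subset\CX(G)$ and $\CA_n\subset\CX_n$.

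We will use the following two results.

\begin{thm}[\cite{Lab}, \cite{GW}]\label{gwthm}
Projective Anosov representations form an open subset of $\Hom(\Gamma,\SL_n(\CC))$. Each of them has equivariant boundary maps $\xi_\rho\colon\partial\Gamma\to\PP(\CC^n)$ and $\xi^*_\rho\colon\partial\Gamma\to\PP((\CC^n)^*)$ such that:

(i) $\xi_\rho(x)$ and $\xi^*_\rho(x)$ are continuous in $(\rho,x)$;

(ii) the lines $\xi_\rho(x)$ and $\xi^*_\rho(y)$ pair non-trivially whenever $x\ne y$;

(iii) for $\gamma\in\Gamma_\infty$, the element $\rho(\gamma)$ and its contragredient are proximal, with attracting lines $\xi_\rho(\gamma^+)$ and $\xi^*_\rho(\gamma^+)$.
\end{thm}

\begin{thm}[\cite{KP}]\label{kpthm}
A representation $\rho\colon\Gamma\to\SL_n(\CC)$ is projective Anosov if and only if there is $c>0$ such that $\log|\lambda_1(\gamma)/\lambda_2(\gamma)|\ge c|\gamma|_\infty$ for all $\gamma\in\Gamma$.
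\end{thm}

In particular, the Anosov property depends only on the character, and $\CA_n$ is open in $\CX_n$.

\subsubsection{Reduction to the projective case}\label{redsec}
Given $(G,\theta)$, choose an irreducible algebraic representation $\tau\colon G\to\SL_n(\CC)$ whose highest weight is a combination, with positive coefficients, of the fundamental weights corresponding to $\theta$. Its kernel is finite by our assumption on $\theta$, and $\log(\sigma_1/\sigma_2)(\tau(g))=\min_{\alpha\in\theta}\alpha(\kappa(g))$. Therefore
\begin{equation}\label{redeq}
\CA_\theta(G)=\tau_*^{-1}(\CA_n),
\end{equation}
and $\tau_*\colon\CA_\theta(G)\to\CA_n$ is a finite holomorphic map. This standard reduction goes back to \cite{GW}.

\subsection{The gap function}\label{gapsec}
For $\gamma\in\Gamma_\infty$, consider the continuous non-positive function
$$u_\gamma=\frac{1}{|\gamma|_\infty}\log\left|\frac{\lambda_2(\gamma)}{\lambda_1(\gamma)}\right|$$
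on $\CX_n$, and define the {\em gap function} by $m=-\sup_{\gamma\in\Gamma_\infty}u_\gamma$. The sets $\{m\ge c\}$ are closed in $\CX_n$, and Theorem~\ref{kpthm} says that $\CA_n=\{m>0\}$. Hence
\begin{equation}\label{compacteq}
\{\chi\in\CX_n:\ m(\chi)\ge c,\ \|\chi\|\le C\}
\end{equation}
is a compact subset of $\CA_n$ for any $c,C>0$.

On the open set where $\gamma$ is proximal, $\lambda_1(\gamma)$ is a simple root of the characteristic polynomial, and so it is holomorphic. Therefore the polynomial $\prod_{j\ge2}(T-\lambda_j(\gamma)/\lambda_1(\gamma))$ has holomorphic coefficients there. The logarithm of the spectral radius is a psh function of a matrix by \cite{Ves}. Applying this to the companion matrix, we see that $u_\gamma$ is psh wherever $\gamma$ is proximal, and in particular on $\CA_n$.

\begin{prop}\label{gapprop}
(i) Let $Z$ be a connected complex manifold and $f\colon Z\to\CX_n$ a holomorphic map such that each $\gamma\in\Gamma_\infty$ is proximal at each point of $f(Z)$. If $f(Z)$ meets $\CA_n$, then $m\circ f$ has a positive lower bound on every compact subset of $Z$. In particular, $f(Z)\subset\CA_n$.

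(ii) The function $m$ has a positive lower bound on every compact subset of $\CA_n$.
\end{prop}
\begin{proof}
(i) The functions $u_\gamma\circ f$ are psh and negative. Hence the upper semicontinuous regularization $u$ of their supremum is psh, and $-m\circ f\le u\le0$. The non-empty open set $f^{-1}(\CA_n)$ is the union of the closed sets $\{m\circ f\ge1/j\}$, $j\ge1$. By Baire's theorem one of them has an interior point, and $u<0$ at that point. By the maximum principle $u<0$ on all of $Z$. Being upper semicontinuous, $u$ has a negative maximum on each non-empty compact set.

(ii) Let $Z\to\CA_n$ be a resolution of singularities. It is proper and surjective, so the preimage of a compact set is compact and meets only finitely many components of $Z$. It remains to apply (i) to these components.
\end{proof}

\subsection{The residue function}
For $\gamma\in\Gamma_\infty$, set
$$\mu_\gamma=\lambda_1(\gamma)/\lambda_n(\gamma)=\lambda_1(\gamma)\lambda_1(\gamma^{-1}).$$
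This is a holomorphic function on $\CA_n$, and $|\mu_\gamma|>1$. Given a loop $c\colon S^1\to\pi^{-1}(\CA_n)$, we define $\Res_c(\gamma)\in\ZZ$ to be the winding number of $\mu_\gamma\circ\pi\circ c\colon S^1\to\CC^\times$. For example, if $c$ is the core of a holomorphic family over an annulus with coordinate $t$, then $\Res_c(\gamma)$ is the coefficient of $dt/t$ in the Laurent expansion of $d\log\mu_\gamma$.

\begin{prop}\label{resprop}
If $\Gamma$ is one-ended, then $\Res_c(\gamma)=0$ for any loop $c$ and any $\gamma\in\Gamma_\infty$. Moreover, there is a holomorphic function $L_\gamma$ on $\CA_n$ such that $e^{L_\gamma}=\mu_\gamma$, and hence $\re L_\gamma>0$.
\end{prop}
\begin{proof}
Write $c=(\rho_s)_{s\in S^1}$ and $a=\Res_c(\gamma)$. Complex line bundles on the circle are trivial, so we can choose generators $\phi^\pm_s$ of the lines $\xi^*_{\rho_s}(\gamma^\pm)$ continuously in $s$. By Theorem~\ref{gwthm}(iii),
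$$\phi_s^-\circ\rho_s(\gamma)=\lambda_1(\gamma)\phi_s^-,\qquad\phi_s^+\circ\rho_s(\gamma)=\lambda_n(\gamma)\phi_s^+.$$
The set $\Omega=\partial\Gamma\setminus\{\gamma^+,\gamma^-\}$ is non-empty. For $x\in\Omega$, put $F(x,s)=\phi_s^-(v)/\phi_s^+(v)$, where $v$ generates $\xi_{\rho_s}(x)$. By parts (i) and (ii) of the same theorem, $F$ is a continuous map $\Omega\times S^1\to\CC^\times$, and by the equivariance $F(\gamma x,s)=\mu_\gamma(\pi(\rho_s))F(x,s)$. Thus, the winding number $d(x)$ of $F(x,\cdot)$ is a locally constant function on $\Omega$ satisfying
\begin{equation}\label{windeq}
d(\gamma x)=d(x)+a.
\end{equation}

Choose an open neighborhood $U$ of $\gamma^+$ with $\gamma^-\notin\overline U$. Then $K=\overline U\setminus\gamma U$ is a compact subset of $\Omega$. Its translates by the powers of $\gamma$ cover $\Omega$: for $x\in\Omega$ there is a least $k\in\ZZ$ with $\gamma^kx\in U$, and then $\gamma^kx\in K$. The function $d$ is bounded on $K$. If $a\ne0$, then \eqref{windeq} shows that a level set of $d$ is contained in finitely many translates of $K$. Being closed in $\Omega$, it is compact. It is also open in $\partial\Gamma$ and does not contain $\gamma^+$. Since some level set is non-empty, this contradicts the connectedness of $\partial\Gamma$. So $a=0$.

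The space $\pi^{-1}(\CA_n)$ is locally path connected, hence $\mu_\gamma\circ\pi$ has a continuous logarithm on it. This logarithm is constant on the fibers of $\pi$, as they are connected. Since $\pi$ is a quotient map, it descends to a continuous logarithm $L_\gamma$ of $\mu_\gamma$, which is then holomorphic.
\end{proof}

\section{The main results}
We now state the results on Anosov loci, postponing the proofs to \S\ref{proofsec}. Here $G$ is a connected complex semisimple group, and $\theta$ meets each of its simple factors.

\subsection{Holomorphic convexity}
Let $\CR\subset\CO(\CA_n)$ be the $\CC$-algebra generated by the traces $\tr_\gamma$, $\gamma\in\Gamma$, and the functions $\lambda_1(\gamma)^{-1}$, $\gamma\in\Gamma_\infty$.

\begin{thm}\label{steinthm}
Let $\Gamma$ be any non-elementary hyperbolic group. Then,

(i) $\CA_\theta(G)$ is a Stein space, and its connected components are Kobayashi hyperbolic;

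(ii) $\CA_n$ is isomorphic to a locally closed subspace of a polydisc, and $\CR$ is dense in $\CO(\CA_n)$ for the locally uniform convergence;

(iii) if $f\colon Z\to\CX(G)$ is a holomorphic map from a connected complex manifold, then $Z\setminus f^{-1}(\CA_\theta(G))$ is either empty or non-pluripolar.
\end{thm}

\begin{rem}
By \cite{Hamm}, a Stein space of complex dimension $d$ has the homotopy type of a CW complex of dimension at most $d$. So (i) also restricts the topology of the components of $\CA_\theta(G)$. Part (iii) implies, for instance, that the Anosov property cannot be lost at an isolated point of a holomorphic family.
\end{rem}

\subsection{Hyperconvexity}
The central result of the paper is the following extension of Krushkal's theorem. It applies, in particular, to the fundamental groups of closed negatively curved manifolds of dimension at least two.

\begin{thm}\label{hyperthm}
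Assume that $\Gamma$ is one-ended. Then,

(i) $\CA_\theta(G)$ is hyperconvex;

(ii) if $E$ is a closed pluripolar subset of a connected complex manifold $Z$, then any holomorphic map $Z\setminus E\to\CA_\theta(G)$ extends to a holomorphic map $Z\to\CA_\theta(G)$.
\end{thm}

\begin{rem}\label{freerem}
Both assertions fail for the free group on generators $a,b$. Fix $h\in\SL_2(\CC)$ with no zero entries, and set $\rho_t(a)={\rm diag}(t^{-1},t)$ and $\rho_t(b)=h\rho_t(a)h^{-1}$. For small $t\ne0$ this is a Schottky group, and $\tr\,\rho_t(a)\to\infty$ as $t\to0$. So (ii) fails, and we will see that (ii) follows from (i). Composing with the irreducible representation of dimension $n$ gives an example in each $\CA_n$.
\end{rem}

\subsection{Completeness}
For a simple root $\alpha$ and $\gamma\in\Gamma_\infty$, let $\ell_{\alpha,\gamma}$ be the continuous function on $\CX(G)$ obtained by applying $\alpha$ to the Jordan projection of $\rho(\gamma)$. For $\SL_n(\CC)$ these are the functions $\log|\lambda_i(\gamma)/\lambda_{i+1}(\gamma)|$.

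\begin{thm}\label{kobthm}
Let $\Gamma$ be any non-elementary hyperbolic group, and let $d_K$ be the Kobayashi distance on a connected component of the Borel Anosov locus. Then the closed balls of $d_K$ are compact, and for all $\alpha$ and $\gamma$ one has
\begin{equation}\label{harnackeq}
\left|\log\ell_{\alpha,\gamma}(\chi)-\log\ell_{\alpha,\gamma}(\chi')\right|\le d_K(\chi,\chi').
\end{equation}
\end{thm}

\section{Proofs}\label{proofsec}

\subsection{A barrier along the finite boundary}
The function $-m$ is a natural candidate for a barrier. To have a function that is visibly continuous, we replace it by a locally finite maximum.

\begin{lem}\label{barrierlem}
There is a continuous psh function $w<0$ on $\CA_n$ such that $w(\chi_j)\to0$ for any sequence $\chi_j\in\CA_n$ converging to a point of $\CX_n\setminus\CA_n$.
\end{lem}
\begin{proof}
For $k\ge1$, the set $K_k=\{\chi\in\CX_n\setminus\CA_n:\|\chi\|\le k\}$ is compact, and $m=0$ on it. Hence there is a non-empty finite set $T_k\subset\Gamma_\infty$ such that $w_k:=\max_{\gamma\in T_k}u_\gamma>-1/k^2$ on $K_k$. The function $w_k$ is continuous on $\CX_n$ and psh on $\CA_n$. Set $w=\sup_k kw_k$.

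Since $kw_k\le-km$, Proposition~\ref{gapprop}(ii) shows that $kw_k\to-\infty$ uniformly on compact subsets of $\CA_n$. So $w$ is locally the maximum of finitely many functions $kw_k$, and therefore it is continuous, psh and negative. If $\chi_j\to\chi\notin\CA_n$, then $\chi\in K_k$ for all large $k$, and $\liminf_jw(\chi_j)\ge kw_k(\chi)>-1/k$. Let $k$ tend to infinity.
\end{proof}

We will also need the following standard fact. Let $E$ be a closed pluripolar subset of a connected complex manifold $Z$, and let $u<0$ be a psh function on $Z\setminus E$. Then $u$ extends to a psh function on $Z$, which is negative by the maximum principle. By upper semicontinuity,
\begin{equation}\label{removeq}
\text{each point of $Z$ has a neighborhood $U$ with }\ \sup\nolimits_{U\setminus E}u<0.
\end{equation}

\subsection{Proof of Theorem~\ref{steinthm}}

\subsubsection{Convexity with respect to $\CR$}
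Let $K\subset\CA_n$ be compact, and let
$$\widehat K=\{\chi\in\CA_n:\ |f(\chi)|\le\max\nolimits_K|f|\ \text{ for all }f\in\CR\}.$$
By Proposition~\ref{gapprop}(ii), there are $c,C>0$ such that $m\ge c$ and $\|\cdot\|\le C$ on $K$. Clearly, $\|\cdot\|\le C$ on $\widehat K$. Fix $\gamma\in\Gamma_\infty$, put $\nu_j=\lambda_j(\gamma)/\lambda_1(\gamma)$, and consider the functions
$$p_k=\lambda_1(\gamma)^{-k}\,\tr_{\gamma^k}-1=\sum_{j=2}^n\nu_j^k\in\CR,\qquad k\ge1.$$
The inequality $|p_k|\le(n-1)e^{-ck|\gamma|_\infty}$ holds on $K$, and hence on $\widehat K$. At any point of $\CA_n$, the series
$$\sum_{k\ge1}p_kT^k=\sum_{j=2}^n\frac{\nu_jT}{1-\nu_jT}$$
has radius of convergence exactly $|\nu_2|^{-1}$, because summands with a common pole are equal and cannot cancel. It follows that $|\nu_2|\le e^{-c|\gamma|_\infty}$ on $\widehat K$. As $\gamma$ is arbitrary, $\widehat K$ is a closed subset of the compact set \eqref{compacteq}.

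Thus $\CA_n$ is holomorphically convex. The traces separate its points, so it is Stein. A space finite over a Stein space is Stein, and hence $\CA_\theta(G)$ is Stein by \S\ref{redsec}.

\subsubsection{Density of $\CR$}
Keep $K$ as above, and choose a relatively compact open neighborhood $U\subset\CA_n$ of $\widehat K$. By compactness of $\partial U$, there are $f_1,\dots,f_r\in\CR$ such that $|f_i|<1$ on $K$ and $\max_i|f_i|>1$ on $\partial U$. Add to this list small non-zero multiples of the traces $\tr_\gamma$, $\gamma\in S$. Then the $f_i$ embed the neighborhood $\{\chi\in U:\max_i|f_i(\chi)|<1\}$ of $K$ as a closed subspace of the unit polydisc. By Cartan's Theorem B, a holomorphic function on this subspace extends to the polydisc. The Taylor polynomials of the extension give elements of $\CR$ that approximate the function uniformly on $K$.

\subsubsection{The bounded embedding}
Let $\Phi$ be the map on $\CA_n$ whose coordinates are $\lambda_1(\gamma)^{-1}$ and $\lambda_1(\gamma)^{-1}\tr_\gamma$ for $\gamma\in S_\infty$, and $\tr_\gamma$ for $\gamma\in S\setminus S_\infty$. All of them are bounded by $n$. The inclusion $\CA_n\hookrightarrow\CC^S$ equals $\Psi\circ\Phi$, where $\Psi$ divides the second coordinate of each pair by the first one, and is defined where the latter are non-zero. So $\Phi$ is a section of $\Psi$ over the locally closed subspace $\CA_n\subset\CC^S$, and hence it is a locally closed embedding. This completes the proof of (ii).

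In particular, the components of $\CA_n$ are Kobayashi hyperbolic. Hyperbolicity is inherited by the source of a finite holomorphic map, see \cite[\S3.2]{Kob}, and (i) follows.

\subsubsection{Removable sets}
By \eqref{redeq}, it is enough to prove (iii) for $\CA_n$. Assume that the closed set $E=Z\setminus f^{-1}(\CA_n)$ is pluripolar and contains a point $z$. Choose $z_j\in Z\setminus E$ tending to $z$. Then $w(f(z_j))\to0$ by Lemma~\ref{barrierlem}, contrary to \eqref{removeq} applied to $w\circ f$. \qed

\subsection{Proof of Theorem~\ref{hyperthm}}

\subsubsection{A barrier at infinity}
Let $L_\gamma$ be as in Proposition~\ref{resprop}, and set
$$v=\max_{\gamma\in S_\infty}\left(-\re\frac1{L_\gamma}\right).$$
This is a negative continuous psh function on $\CA_n$. We have
$$0<\re\frac1{L_\gamma}=\frac{\re L_\gamma}{|L_\gamma|^2}\le\frac1{\re L_\gamma}=\frac1{\log|\mu_\gamma|}.$$
So, if $v(\chi)\le-\varepsilon$, then $|\mu_\gamma(\chi)|\le e^{1/\varepsilon}$ for all $\gamma\in S_\infty$, and $\|\chi\|\le ne^{1/\varepsilon}$ by \eqref{traceeq}.

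\subsubsection{The exhaustion}
Set $\varphi=\max(v,w)$, with $w$ given by Lemma~\ref{barrierlem}. Then $\varphi$ is continuous, psh and negative. The set $\{\varphi\le-\varepsilon\}$ is closed in $\CA_n$. It is bounded in $\CX_n$ because $v\le-\varepsilon$ on it, and it has no limit points in $\CX_n\setminus\CA_n$ because $w\le-\varepsilon$ on it. Hence it is compact. Since $\tau_*\colon\CA_\theta(G)\to\CA_n$ is proper, the function $\varphi\circ\tau_*$ has the same properties on $\CA_\theta(G)$. This proves (i).

\subsubsection{Extension of maps}
Let $f\colon Z\setminus E\to\CA_\theta(G)$ be holomorphic. By \eqref{removeq} applied to $\varphi\circ\tau_*\circ f$, each point of $E$ has a neighborhood $U$ such that $f(U\setminus E)$ lies in a compact set $K\subset\CA_\theta(G)$. The affine coordinates of $f$ are bounded on $U\setminus E$, and so they extend holomorphically to $U$. Since $U\setminus E$ is dense in $U$, the extension takes values in $K$. This proves (ii). \qed

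\subsection{Proof of Theorem~\ref{kobthm}}\label{kobsec}
For each simple root $\beta$, choose an irreducible representation $\tau_\beta$ of $G$ whose highest weight is a positive multiple of the corresponding fundamental weight. If $\rho$ is Borel Anosov, then $\tau_\beta\circ\rho$ is projective Anosov, and so the logarithm of the spectral radius of $\tau_\beta(\rho(\gamma))$ is pluriharmonic on the Borel Anosov locus. The fundamental weights form a basis, hence $\ell_{\alpha,\gamma}$ is a linear combination of these functions. Thus $\ell_{\alpha,\gamma}$ is pluriharmonic there, and it is positive by the definition of an Anosov representation applied to the powers of $\gamma$.

By Harnack's inequality, the logarithm of a positive harmonic function on $\DD$ is $1$-Lipschitz for the hyperbolic metric. Applying this along chains of holomorphic discs gives \eqref{harnackeq}.

Consequently, the closed ball of radius $R$ around $\chi$ is contained in the set
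$$B=\{\chi'\in\CX(G):\ e^{-R}\ell_{\alpha,\gamma}(\chi)\le\ell_{\alpha,\gamma}(\chi')\le e^R\ell_{\alpha,\gamma}(\chi)\ \text{ for all }\alpha,\gamma\},$$
which is closed in $\CX(G)$. Let $\tau$ be as in \S\ref{redsec}. The upper bounds show that the traces $\tr_\gamma\circ\tau_*$, $\gamma\in S$, are bounded on $B$. Since $\tau_*$ is finite, $B$ is compact. Next, $\log|\lambda_1(\gamma)/\lambda_2(\gamma)|\circ\tau_*=\min_\alpha\ell_{\alpha,\gamma}$, so the lower bounds give $m\circ\tau_*\ge e^{-R}m(\tau_*\chi)>0$ on $B$. Hence $B$ lies in the Borel Anosov locus. The distance $d_K$ is continuous, so the ball is a closed subset of $B$. \qed

\section{Bers slices in higher rank}\label{opersec}
So far we have worked with the entire Anosov locus. We now consider its intersection with a space of opers, where the situation turns out to be as close to the classical one as one could hope.

\subsection{Anosov opers}
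Let $\Sigma=\Gamma\backslash\DD$ be a compact Riemann surface of genus $g\ge2$, and let $\ell_\Sigma(\gamma)$ denote the translation length of $\gamma\ne1$ on $\DD$. We identify $\partial\Gamma$ with the unit circle. Fix a lift of $\Gamma$ to ${\rm SU}(1,1)$. It determines square roots of the derivatives of the elements of $\Gamma$, and hence an action on $\CO(\DD)$ by
$$(\gamma\cdot y)(z)=y(\gamma^{-1}z)\left((\gamma^{-1})'(z)\right)^{(1-n)/2}.$$
An {\em $\SL_n$-oper} is an operator $D=\partial_z^n+q_2\partial_z^{n-2}+\dots+q_n$ with $q_i\in\CO(\DD)$, whose space of solutions $V_D$ is preserved by this action. Opers form an affine space $\Op_n(\Sigma)$ of dimension $(n^2-1)(g-1)$. Identifying $V_D$ with $\CC^n$ by the $(n-1)$-jet at the origin, we obtain a holomorphic family of representations $\rho_D\colon\Gamma\to\SL_n(\CC)$. The induced map $\Op_n(\Sigma)\to\CX_n$ is proper, see \cite{Wen}.

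The solutions of the {\em Fuchsian oper} $\partial_z^n$ are the polynomials of degree less than $n$. Its monodromy is projective Anosov, and the line $\xi(x)$ is spanned by $(z-x)^{n-1}$.

\begin{defin}
The {\em Bers slice} $\CB_n(\Sigma)$ is the connected component of the Fuchsian oper in the open set of opers with projective Anosov monodromy.
\end{defin}

\begin{thm}\label{bersthm}
For each $n\ge2$ there is a constant $C_n$ such that
\begin{equation}\label{berseq}
\log\left|\frac{\lambda_1(\rho_D(\gamma))}{\lambda_n(\rho_D(\gamma))}\right|\le C_n\,\ell_\Sigma(\gamma)
\end{equation}
for any $\Sigma$, any $D\in\CB_n(\Sigma)$ and any $\gamma\ne1$. The slice $\CB_n(\Sigma)$ is a bounded hyperconvex domain in $\Op_n(\Sigma)$.
\end{thm}

\begin{rem}
It follows that $\CB_n(\Sigma)$ carries a complete K\"ahler--Einstein metric by \cite{MY}, and that its Bergman metric is complete by \cite{BP} and \cite{Her}.
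\end{rem}

\subsection{Zero-free solutions}
For $D\in\CB_n(\Sigma)$ and $x\in\partial\Gamma$, let $y_x\in V_D$ be a generator of the line $\xi_{\rho_D}(x)$. The next lemma is our substitute for the univalence of the developing map.

\begin{lem}\label{zerolem}
For any $D\in\CB_n(\Sigma)$ and $x\in\partial\Gamma$, the function $y_x$ has no zeros in $\DD$.
\end{lem}
\begin{proof}
Let $W\subset\CB_n(\Sigma)$ be the set of opers for which the assertion holds for all $x$. It contains the Fuchsian oper. Choose a compact set $K\subset\DD$ with $\Gamma K=\DD$. Since $\gamma\cdot y_x$ is proportional to $y_{\gamma x}$, an oper belongs to $W$ as soon as $y_x(z)\ne0$ for all $(x,z)$ in the compact set $\partial\Gamma\times K$. So $W$ is open by Theorem~\ref{gwthm}(i).

Now let $D_j\in W$ converge to $D\in\CB_n(\Sigma)$, and fix $x$. After rescaling, the corresponding zero-free solutions of $D_j$ converge locally uniformly to the non-zero solution $y_x$ of $D$. By Hurwitz's theorem $y_x$ has no zeros. So $W$ is also closed, and $W=\CB_n(\Sigma)$.
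\end{proof}

\begin{lem}\label{koebelem}
For each $n$ there is a constant $M_n$ with the following property. Let $V\subset\CO(\DD)$ be a subspace of dimension $n$, and let $T\subset\PP(V)$ be a non-empty connected set of lines spanned by zero-free functions. If the number
$$M=\sup\left\{(1-|z|^2)\left|\frac{y'(z)}{y(z)}-\frac{\tilde y'(z)}{\tilde y(z)}\right|:\ [y],[\tilde y]\in T,\ z\in\DD\right\}$$
is finite, then $M\le M_n$.
\end{lem}
\begin{proof}
Assume that there is a sequence of pairs $(V,T)$ with $M$ finite and tending to infinity. We omit the index of the sequence from the notation. The number $M$ does not change when the functions are composed with an automorphism of $\DD$. So we may assume that there is $[y_0]\in T$ such that the function
$$[y]\longmapsto\left|(\log(y/y_0))'(0)\right|$$
takes a value at least $M/2$ on $T$. This function is continuous and vanishes at $[y_0]$. Since $T$ is connected, there are $[y_1],\dots,[y_n]\in T$ at which it equals $kM/(2n)$, for $k=1,\dots,n$. For $0\le k\le n$ and $|\zeta|<M$, set
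$$f_k(\zeta)=\frac{(y_k/y_0)(\zeta/M)}{(y_k/y_0)(0)}.$$
Then $f_k(0)=1$, $|f'_k(0)|=k/(2n)$, and $|f_k'/f_k|\le(1-|\zeta|^2/M^2)^{-1}$.

By Montel's theorem, after passing to a subsequence, each $f'_k/f_k$ converges locally uniformly on $\CC$ to an entire function bounded by $1$. By Liouville's theorem, the limit is a constant $a_k$, and $|a_k|=k/(2n)$. Hence $f_k\to e^{a_k\zeta}$. The Wronskian of $f_0,\dots,f_n$ vanishes identically, because these $n+1$ functions lie in a space of dimension $n$. On the other hand, its value at the origin tends to the Vandermonde determinant of the distinct numbers $a_0,\dots,a_n$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{bersthm}}
Fix $D\in\CB_n(\Sigma)$. By Lemma~\ref{zerolem}, the forms $\omega_{x,x'}=d\log(y_x/y_{x'})$ are holomorphic on $\DD$. They depend continuously on $x,x'\in\partial\Gamma$, and $\gamma^*\omega_{\gamma x,\gamma x'}=\omega_{x,x'}$. Since $\Gamma$ acts cocompactly on $\partial\Gamma\times\partial\Gamma\times\DD$, their hyperbolic norms are bounded. So Lemma~\ref{koebelem} applies to $V_D$ and to the connected set $\xi_{\rho_D}(\partial\Gamma)$, and shows that these norms are at most $C_n:=M_n/2$.

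For $\gamma\ne1$, the functions $y_{\gamma^+}$ and $y_{\gamma^-}$ are eigenvectors of $\rho_D(\gamma)$ with the eigenvalues $\lambda_1$ and $\lambda_n$. Therefore their ratio $h=y_{\gamma^+}/y_{\gamma^-}$ satisfies $h\circ\gamma^{-1}=\mu_\gamma h$. Take a point $z$ on the axis of $\gamma$. Integrating along the axis, we get
$$\log|\mu_\gamma|=\re\int_z^{\gamma^{-1}z}\omega_{\gamma^+,\gamma^-}\le C_n\,\ell_\Sigma(\gamma),$$
which is \eqref{berseq}.

By \eqref{traceeq}, the image of $\CB_n(\Sigma)$ in $\CX_n$ is bounded. As the map $\Op_n(\Sigma)\to\CX_n$ is proper, $\CB_n(\Sigma)$ is bounded too. Finally, $\CB_n(\Sigma)$ is closed in the preimage of $\CA_n$, so the map $\CB_n(\Sigma)\to\CA_n$ is proper. The group $\Gamma$ is one-ended, and the pullback of the function given by Theorem~\ref{hyperthm}(i) is a negative continuous psh exhaustion of $\CB_n(\Sigma)$. A domain with such an exhaustion is pseudoconvex, hence Stein, and so $\CB_n(\Sigma)$ is hyperconvex. \qed

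\end{document}
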